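# Prevalence of sinks and elliptic islands at the first bifurcation of thick horseshoes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-parameter families of surface diffeomorphisms just after a first homoclinic tangency of a horseshoe. In the theorems of Palis–Takens, Palis–Yoccoz and Takahasi, attractors have density zero at such a bifurcation. We prove that the opposite holds for thick horseshoes, in generic families which are $C^2$ in the parameter and $C^r$ in the phase variable. *Every* parameter immediately after the bifurcation has infinitely many sinks in the dissipative case, and infinitely many elliptic islands in the area-preserving case. The same mechanism shows that a generic small perturbation of the standard family has elliptic islands at every large parameter.

## 1. Introduction

A basic question of bifurcation theory is what one is likely to see once a hyperbolic system stops being hyperbolic. Newhouse and Palis [NP] made the question quantitative. Let $(f_t)$ be a family of surface diffeomorphisms with a first bifurcation at $t^*$. A phenomenon is *prevalent* if the parameters $t>t^*$ displaying it have positive lower density at $t^*$.

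Suppose the bifurcation is a quadratic tangency between the stable and unstable laminations of a horseshoe, with transverse dimensions $d_s,d_u$. If $d_s+d_u<1$, hyperbolicity has full density [PT1]. If $d_s+d_u>1$, robust tangencies are generically prevalent [MY2]. Nevertheless, for smooth families with $d_s+d_u$ slightly above $1$, Palis and Yoccoz [PY] proved that for a set of parameters of full density, the points which stay near the horseshoe and the tangency have zero area. Takahasi [Ta] obtained the analogous conclusion at the first bifurcation of strongly dissipative Hénon-like families, where the tangency lies inside the limit set. In none of these cases are attractors prevalent.

Berger and Yoccoz [BY, Problem 2] ask for the conclusions of [PY] when $d_s+d_u>3/2$. They list this next to a form of Sinai's conjecture, that the standard map
$$S_k(x,y)=(2x-y+k\sin2\pi x,\ x)$$
of the torus is ergodic and hyperbolic for a set of $k$ of positive measure. We show that both expectations fail for generic families with two derivatives in the parameter.

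Let $\Sigma$ be a closed surface, $T$ a compact interval and $r\ge2$ an integer. A family $F=(f_t)_{t\in T}$ of diffeomorphisms is of class $C^{2,r}$ if the derivatives $\partial_t^i\partial_z^jf_t(z)$ with $i\le2$, $i+j\le r$ exist and are continuous. Thus $C^{2,2}$ means $C^2$. Let $\mathcal F^r$ be the space of these families, with uniform convergence of these derivatives. For $r\ge4$, let $\mathcal F^r_\omega$ be the closure in $\mathcal F^r$ of the $C^\infty$ families preserving a given area form. Both are Baire spaces.

Horseshoes, thickness and first tangencies are defined in Section 2. An *island* is an elliptic periodic orbit with no resonance of order $\le4$ and nonzero first Birkhoff coefficient.

**Theorem A.** *There are a number $\tau_r$ and residual sets $\mathcal R\subset\mathcal F^r$, $\mathcal R_\omega\subset\mathcal F^r_\omega$ with the following property. Let $F$ have a first tangency at $t^*$, for a horseshoe $K$ of thickness $>\tau_r$. Let $U$ be a neighborhood of $K$ and of the orbit of tangency. Then for every $t>t^*$ close enough to $t^*$:*

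(a) *if $F\in\mathcal R$ and $K$ is dissipative, $f_t$ has infinitely many sinks in $U$;*

(b) *if $F\in\mathcal R_\omega$, $f_t$ has infinitely many islands in $U$.*

**Theorem B.** *For every $r\ge4$ there is $k_r$ such that, for any compact interval $T\subset[k_r,\infty)$, the family $(S_k)_{k\in T}$ has a neighborhood $\mathcal U$ in $\mathcal F^r_\omega$ with the following property. If $(f_k)\in\mathcal U\cap\mathcal R_\omega$, then $f_k$ has infinitely many islands for every $k\in T$.*

The families with such a first tangency form a non-empty open set, and their horseshoes have $d_s+d_u$ close to $2$. In Theorem A(a) the points which never leave $U$ contain an open set, for all parameters just after the bifurcation. For large $r$, Moser's theorem [Mo] surrounds each island by invariant discs, so no map of a family in Theorem B is ergodic.

It follows that a solution of the problem of Berger and Yoccoz in all dimensions, or a proof of ergodicity for large $k$, cannot be stable under $C^{2,r}$ perturbations of the family, however large $r$ is. We prove nothing about families with three or more derivatives in the parameter, nor about $(S_k)$ itself.

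Newhouse [N1, N2] found infinitely many sinks for residual subsets of parameter intervals. Duarte [Du] found infinitely many elliptic orbits of $S_k$ for a residual set of large $k$. These sets may have measure zero, and results in that direction are in [TY, GK]. Positive metric entropy of $S_k$ for all large $k$ is the subject of the recent preprint [O]. Non-generic families with infinitely many sinks along an interval were found by Turaev (as reported in [Be1]) and by Benedicks, Martens and Palmisano [BMP].

The closest earlier work is that of Berger [Be1, Be2]. He constructed open sets of families in which a generic family has infinitely many sinks at every parameter, for surface endomorphisms and for diffeomorphisms in dimension at least three. His tool is a *paratangency*, a tangency which unfolds so slowly that a small perturbation freezes it on a parameter interval (see also [MT]). We borrow this freezing step and the final Baire argument. His paratangencies come from parablenders, which are not available for surface diffeomorphisms. Moreover, near a first tangency all the primary tangencies unfold with nearly the same nonzero speed.

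We use instead orbits which pass three times through the fold. The second passage cancels the speed of the first, and the third cancels the resulting acceleration. Secondary tangencies go back to Gonchenko, Shilnikov and Turaev [GST], and the fact that they may unfold in either direction to Kan, Koçak and Yorke [KKY]. The difficulty is to obtain both cancellations, very accurately, at every parameter. We use independent random translations, in the spirit of Moreira and Yoccoz [MY1], and a sumset pigeonhole argument familiar from additive combinatorics.

Section 2 reduces the theorems to a perturbation statement. Section 3 analyzes the orbits with three passages, and Section 4 shows that they are abundant. Section 5 constructs the perturbation, and Section 6 proves the theorems. An appendix contains two routine computations.

## 2. Preliminaries

In this section we fix the terminology and state the main proposition.

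### 2.1. Constants

Put
$$\gamma=\frac1{4(r+7)},\qquad n_0=\lceil 80/\gamma\rceil,\qquad \Lambda=100(n_0+1),\qquad \eta=\frac{\gamma}{100\Lambda}.$$
Choose an integer $M\ge100$ with $\log(M-2)>(1-\eta)\log M$, and let $\tau_r=M^3$.

Once a smooth family is given, we let a number $P$ tend to $0$ and use the scales
$$\ell=P^\gamma,\qquad \varepsilon=\ell^{r+7}=P^{1/4},\qquad R=P^\Lambda,\qquad \delta=R^2P^3,\qquad \Delta=R^2P^6 .$$
The constants $c,C$, and those implicit in $O(\cdot)$, $\lesssim$, $\asymp$, may depend on the family but not on $P$. The notation $\tilde O(\cdot)$ allows an additional power of $\log(1/P)$.

### 2.2. Horseshoes

We identify $Q=[-1,1]^2$ with a square in a chart. In the area-preserving case, the area form there is a constant multiple of $dx\,dy$. A *horseshoe* of $f$ is given by a finite alphabet with at least two letters, and functions $A_a,B_a\colon Q\to(-1,1)$ such that
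$$f(A_a(x,y),y)=(x,B_a(x,y)),\qquad |\partial_xA_a|+|\partial_yA_a|<1,\qquad |\partial_xB_a|+|\partial_yB_a|<1 .$$
The *strips* $V_a=\{(A_a(x,y),y)\}$ are required to be pairwise disjoint, and $K$ is their maximal invariant set. The horseshoe is *dissipative* if $|\det Df|<1$ on the strips. From now on it is dissipative, or else the family preserves area.

As in [PY], a word $w$ of length $n$ defines functions $A_w,B_w$ by $f^n(A_w(x,y),y)=(x,B_w(x,y))$, the orbit visiting the strips in the order $w$. Then $\det Df^n=\partial_yB_w/\partial_xA_w$. Put
$$p(w)=|\partial_xA_w(0,0)|,\qquad q(w)=|\partial_yB_w(0,0)|.$$
Letting $w$ grow to the right gives the *stable leaves* $x=s(y)$. Letting it grow to the left gives the *unstable leaves* $y=u(x)$.

A *gap* of a Cantor set in $\mathbb R$ is a component of its complement. The *thickness* of the horseshoe is the supremum of the $\tau$ such that, on every horizontal line of $Q$, any two gaps of the set cut out by the stable leaves, not both unbounded, satisfy
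$$\operatorname{dist}(O,O')\ge\tau\min(|O|,|O'|),\tag{1}$$
and likewise for the unstable leaves on vertical lines. Thickness varies continuously in the $C^2$ topology ([N2], [PT2, Chapter 4]).

Let the family be $C^\infty$. A *vertical curve over $w$* is a graph $x=A_w(\xi(y,t),y,t)$, where the derivatives of $\xi$ of each order are bounded independently of $w$. Horizontal curves over $w$ are defined symmetrically. Stable leaves whose itinerary begins with $w$, and vertical curves over $ww'$, are vertical curves over $w$. The next lemma is proved in Appendix A.1.

**Lemma 2.1.** *Let $w$ have length $n\ge1$.*

(a) *The derivatives of $A_w,B_w$ of each order in $(x,y,t)$ are bounded independently of $w$. We have $p(ww')\asymp p(w)p(w')$ and $q(w)\lesssim p(w)$, and $p(w)$ decays exponentially in $n$. In the dissipative case $q(w)/p(w)\to0$ as $n\to\infty$.*

(b) *The derivatives of positive order of $\log|\partial_xA_w|$ and $\log|\partial_yB_w|$ are $O(n)$. The first derivatives in $x,y$ are $O(1)$.*

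(c) *Two vertical curves over $w$ differ by $O(n^jp(w))$, together with their derivatives of order $\le j$ in $(y,t)$. If they are over $wa$ and $wa'$ with $a\ne a'$, their distance is $\asymp p(w)$, and its logarithm is uniformly Lipschitz in $y$. The same holds for horizontal curves, with $q$ in place of $p$.*

(d) *$\log|\partial_xA_w|=\sum_{i<n}\varphi_i$. Here $\varphi_i$ is a smooth function, depending only on the $i$-th letter, of $t$, the $i$-th point of the orbit, and the slope there of the image of the initial horizontal line.*

### 2.3. Thick Cantor sets

An interval $J$ is *full* for a Cantor set if it lies in its convex hull and meets no gap longer than $|J|/10$. It is *good* if the same holds with $|J|/M$.

**Lemma 2.2.** *Suppose the bounded gaps satisfy (1) with $\tau=M^3/2$. Cut $J$ into $M$ equal parts. If $J$ is full, all but $M/10+2$ parts are good. If $J$ is good, all but two are good.*

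*Proof.* By (1), at most one gap longer than $|J|/M^2$ meets $J$. Any part disjoint from it is good. ∎

By iteration, an interval $J$ which is full for two such sets contains a common point of them. For small $\rho$, its middle third contains $\gtrsim(|J|/\rho)^{0.9}$ disjoint intervals of length $\asymp\rho$ which are good for both.

**Lemma 2.3.** *Let the thickness be $>\tau_r$ and $\rho\le p(w)$. There are $\gtrsim(p(w)/\rho)^{1-\eta}$ words $ww'$ with $p(ww')\asymp\rho$, such that vertical curves over different ones are $\gtrsim\rho$ apart. The same holds for horizontal curves.*

*Proof.* Take a stable leaf over $w$, and let $x$ be its point on a horizontal line. By Lemma 2.1(c), all the leaves within $L=cp(w)$ of $x$ are over $w$. By (1), at most one gap longer than $L/M$ meets $[x-L,x+L]$. Hence $[x-L,x]$ or $[x,x+L]$ is good. Iterating Lemma 2.2 gives $\gtrsim(L/\rho)^{1-\eta}$ leaves which are $\rho$ apart. Truncate their itineraries when $p$ is a small multiple of $\rho$. ∎

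### 2.4. Tangencies

Let $G=(G^1,G^2)=f^N$ send a point $z_*\in\operatorname{int}Q$ of an unstable leaf to a point of a stable leaf in $\operatorname{int}Q\setminus\bigcup_af(V_a)$. For a horizontal curve $u$ and a vertical curve $s$, put
$$E[u,s](x)=s\big(G^2(x,u(x))\big)-G^1(x,u(x)).$$
A quadratic tangency is a nondegenerate critical point of $E$ with critical value $0$. Reflecting $x$ if necessary, we assume $E''>0$. At the critical point we write
$$m=E,\qquad \kappa=\tfrac12E'',\qquad v=\partial_tm,\qquad Y_x=\tfrac{d}{dx}G^2(x,u(x)),\qquad \Gamma=Y_x^2|v|^3/\kappa .$$
Let $E_y=\partial_y(s\circ G^2-G^1)$. At the critical point $E_yY_x=\det DG\neq0$.

We write $G+\theta$ for $G$ followed by the horizontal translation by $\theta$. It makes $u$ tangent to $s$ exactly when $m[u,s]=\theta$.

A quadratic tangency of leaves at $t^*$ is a *first tangency* if $v\ne0$ and, for $t<t^*$ close to $t^*$, no point of an unstable leaf near $z_*$ is sent by $G$ to a stable leaf. This is the local situation of [PT1, PY], and it persists under perturbation of the family. For an example, take an affine horseshoe with narrow gaps. Then compose with an isotopy, supported away from $\bigcup_af(V_a)$, which folds an outermost unstable leaf onto an outermost stable leaf from outside.

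We shall work on a compact interval $I\subset T$, with a rectangle $D\subset\operatorname{int}Q$ and two families $\mathcal L^u,\mathcal L^s$ of leaves. Each family is closed, open and an interval for the transverse order, and the leaves of $\mathcal L^u$ cross $D$. For fixed $x_*,y_*$, write $\hat u=u(x_*)$ and $\hat s=s(y_*)$. We assume the following for all $t\in I$ and all leaves in these families.

**(H1)** $G(D)$ lies in $\operatorname{int}Q$, and is disjoint from $\bigcup_af(V_a)$ and from $f^i(D)$, $0<i<N$. Each $E[u,s]$ has $E''>0$ in $D$ and an interior minimum. The speed $v$ is nonzero, of constant sign.

**(H2)** For some $g\ne0$ and all $(x,y)\in D$, the ratios
$$\frac{(u'-u)(x)}{\hat u'-\hat u},\qquad \frac{(s'-s)(G^2(x,y))}{\hat s'-\hat s},\qquad \frac{E_y(x,y)}{g}$$
are within $1/100$ of $1$.

Since $m$ is a minimum, its increments in $s$ and in $u$ are then $\hat s'-\hat s$ and $g(\hat u'-\hat u)$, up to factors in $[0.9,1.1]$. For each $u$, extend $\hat s\mapsto m[u,s]$ affinely over the bounded gaps, and with slope $1$ outside the convex hull. Let $\bar u$ be the point where this function equals $\theta$. Put
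$$K^s_t=\{\hat s:s\in\mathcal L^s\},\qquad K^u_{t,\theta}=\{\bar u:u\in\mathcal L^u\}.$$
The map $\hat u\mapsto\bar u$ is monotone, and its difference quotients differ by a factor less than $2$. So Lemma 2.2 applies to both sets if the thickness is $>\tau_r$. Their points move with bounded speed in $(t,\theta)$, and a common point is a pair with $m[u,s]=\theta$.

We call $J$ full (or good) *for $(t,\theta)$* if it is so for both sets. A pair $(u,s)$ *lies in $J$* if $\bar u,\hat s\in J$.

**(H3)** For each $t\in I$ there is a full interval for $(t,0)$, of length bounded below.

**Proposition 2.4.** *Let $F$ be a $C^\infty$ family with a horseshoe of thickness $>\tau_r$, satisfying (H1–3). For every $n$ there are $C^\infty$ families arbitrarily $C^{2,r}$-close to $F$ which have, for every $t\in I$, a sink of period $>n$ if the horseshoe is dissipative. If $F$ preserves area, the families preserve area and have an island instead. The orbit consists of three passages from $D$ to $G(D)$, joined by segments in the strips.*

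The next three sections prove this proposition.

## 3. Secondary tangencies

In this section we construct tangencies whose speed and acceleration almost vanish.

**Hypothesis for Sections 3 and 4.** A parameter $t_0\in I$ is fixed, and $t\in I$ satisfies $|t-t_0|\le P$. All words have length $O(\log1/P)$. By Lemma 2.1(b), $p$ and $q$ are then essentially independent of $t$.

Our curves may depend on $t$ and on auxiliary parameters $\lambda$. Such a curve is *admissible* if its derivatives of each order are $\tilde O(1)$, and if it is $o(1)$-close to a leaf of $\mathcal L^u$ or $\mathcal L^s$, in the $C^2$ sense with respect to $t$ and the variable along the curve. For pairs of admissible curves, $\kappa\asymp|v|\asymp1$.

### 3.1. Pulling back a vertical curve

**Lemma 3.1.** *Let $s$ and the horizontal curves $B_w(\cdot,y)$ be admissible. Put $\mu(y)=m[B_w(\cdot,y),s]$, and let $\xi(y)$ be the corresponding critical point. Where $0<\theta-\mu<P$, the preimage of $s$ under $(G+\theta)\circ f^{|w|}$ contains the two curves*
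$$x=\sigma(y)+z\,b(z,y),\qquad z=\pm\sqrt{\theta-\mu(y)} .$$
*Here $\sigma(y)=A_w(\xi(y),y)$ and $b(0,y)=\partial_xA_w(\xi(y),y)/\sqrt\kappa$. We have $b=\tilde O(p(w))$ and $\partial_y\mu=\tilde O(q(w))$, together with all their derivatives.*

*Proof.* The point $(A_w(x,y),y)$ is sent to $s$ when $E[B_w(\cdot,y),s](x)=\theta$. By the Morse lemma with parameters, the solutions are $x=\chi(z,y)$, with $\chi(0,y)=\xi(y)$ and $\partial_z\chi(0,y)=\kappa^{-1/2}$. Take
$$b(z,y)=\int_0^1\partial_xA_w(\chi(hz,y),y)\,\partial_z\chi(hz,y)\,dh .$$
Also $\partial_y\mu=E_y\,\partial_yB_w$. The bounds follow from Lemma 2.1(b). ∎

### 3.2. Cancelling the speed

Let $u$ and $\sigma$ be admissible horizontal and vertical curves. Let $w_1$ be a word with $p(w_1)\asymp P$, such that the curves $A_{w_1}(x,\cdot)$ and $B_{w_1}(\cdot,y)$ are admissible. In the area-preserving case we assume
$$\big|\log\Gamma[u,A_{w_1}(0,\cdot)]-\log\Gamma[B_{w_1}(\cdot,0),\sigma]\big|\ge c .\tag{2}$$

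**Lemma 3.2.** *There are smooth functions $\theta_1^\circ(t,\lambda)$ and $\Theta_1(t,\lambda,\theta_1)$, the latter defined for $|\theta_1-\theta_1^\circ|\le cP^2$, such that*
$$(G+\theta_1)\circ f^{|w_1|}\circ(G+\Theta_1)$$
*makes $u$ quadratically tangent to $\sigma$. Let $Y(t,\lambda,\theta_1)$ be the ordinate of the tangency, and let $\theta_0^\circ=\Theta_1(t,\lambda,\theta_1^\circ)$. Then:*

(a) *the derivatives of order $j$ of $\Theta_1$ and $Y$ are $O(P^{-2j})$;*

(b) *at $\theta_1=\theta_1^\circ$ we have $\partial_t\Theta_1=0$, $|\partial_\theta\Theta_1|\asymp1$ and $|\partial_t^2\Theta_1|\asymp|\partial_t\partial_\theta\Theta_1|\asymp P^{-2}$;*

(c) *$\theta_0^\circ=m[u,A_{w_1}(0,\cdot)]+O(P)$ and $\theta_1^\circ=m[B_{w_1}(\cdot,0),\sigma]+O(P)$. Moreover*
$$\partial_\lambda\theta_0^\circ=E_y\,\partial_\lambda u+\tilde O(P),\qquad \partial_\lambda\theta_1^\circ=\partial_\lambda\sigma+\tilde O(P),$$
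*the right-hand sides being evaluated at suitable points;*

(d) *if only $u$ depends on $\lambda$, then $\partial_\lambda\Theta_1=E_y\,\partial_\lambda u+\tilde O(P)$. If only $\sigma$ depends on $\lambda$, then $\partial_\lambda\Theta_1=-\partial_\theta\Theta_1\cdot\partial_\lambda\sigma(Y)$.*

*Proof.* Apply Lemma 3.1 to $(w_1,\sigma)$, and call the resulting functions $\sigma_1,b,\mu$. We look for a critical value of
$$\mathcal E(x)=E[u,\sigma_1](x)+z\,b(z,y),\qquad y=G^2(x,u(x)),\quad z=\pm\sqrt{\theta_1-\mu(y)} .$$
Let $x^\circ$ be the critical point of $E[u,\sigma_1]$, with data $m_0,\kappa_0,v_0$ and corresponding ordinate $y^\circ$. Put $m_1=\mu(y^\circ)$ and $v_1=\partial_tm_1$. By (H1), $\nu=v_0/v_1$ is positive and $\asymp1$.

Substitute $x=x^\circ+P\zeta$ and $\theta_1=m_1+P^2e$. By Lemma 3.1,
$$\mathcal E=m_0+P^2\Big(\kappa_0\zeta^2+\beta\sqrt{e-\alpha\zeta}+\tilde O(P)\Big),$$
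together with all derivatives in $(\zeta,e,t,\lambda)$, on bounded sets where $e-\alpha\zeta\ge c$. Here
$$\alpha=\partial_y\mu(y^\circ)\,Y_x/P=O(1),\qquad \beta=|b(0,y^\circ)|/P\asymp1,$$
and we have chosen the branch of $z$ which makes the second term positive.

Disregard the error term for a moment, and consider the point where
$$\sqrt{e-\alpha\zeta}=\frac{\beta}{2\nu},\qquad \zeta=\frac{\alpha\nu}{2\kappa_0}.$$
The bracket is critical in $\zeta$ there. Its second derivative is $2\kappa_0(1-\iota)$, where $\iota=\alpha^2\nu^3/(\kappa_0\beta^2)$.

In the dissipative case $\alpha=o(1)$, so $\iota=o(1)$. In the area-preserving case $|\partial_yB_{w_1}|=|\partial_xA_{w_1}|$, and $|E_yY_x|=1$ at the second passage. Substituting the formulas of Lemma 3.1 shows that $\iota$ is the ratio of the two values of $\Gamma$ in (2), up to $o(1)$. In both cases $|1-\iota|\ge c$.

Hence the critical point persists. Its critical value, as a function of $e$, has first derivative $\nu$ and second derivative $-2\nu^3/(\beta^2(1-\iota))$ at the point considered.

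Restoring the error term, the implicit function theorem gives
$$\Theta_1=m_0+P^2\,\Phi\big((\theta_1-m_1)/P^2,\,t,\lambda\big).\tag{3}$$
All derivatives of $\Phi$ are $\tilde O(1)$, and $|\Phi_e|\asymp|\Phi_{ee}|\asymp1$. The same substitution controls $Y$, which gives (a).

The equation $\partial_t\Theta_1=0$ reads $v_0-v_1\Phi_e+P^2\Phi_t=0$. It has a unique solution $e^\circ(t,\lambda)$ near the point above, with derivatives $\tilde O(1)$. Put $\theta_1^\circ=m_1+P^2e^\circ$. Then
$$\partial_t^2\Theta_1=v_1^2\Phi_{ee}P^{-2}+\tilde O(1),\qquad \partial_t\partial_\theta\Theta_1=-v_1\Phi_{ee}P^{-2}+\tilde O(1),$$
which proves (b).

Both $\partial_\lambda\sigma_1$ and $\partial_y\mu$ are $\tilde O(P)$. Differentiating critical values therefore gives
$$\partial_\lambda m_0=E_y\,\partial_\lambda u+\tilde O(P),\qquad \partial_\lambda m_1=\partial_\lambda\sigma+\tilde O(P).$$
With (3), this proves (c) and the first half of (d).

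Finally, $\sigma$ and $\theta_1$ enter only through the equation $\sigma\circ G^2-G^1=\theta_1$ at the second passage. To first order, raising $\sigma$ there is the same as lowering $\theta_1$. The displacement of the critical point of $\mathcal E$ does not affect its value to first order. This proves the second half of (d). ∎

### 3.3. Cancelling the acceleration

Now let $u\in\mathcal L^u$ and $s\in\mathcal L^s$ be leaves. Let $w_2$ be a word with
$$p(w_2)\asymp R^3P^{-2},$$
whose vertical and horizontal curves are admissible. Lemma 3.1 applied to $(w_2,s)$ gives $\sigma_2,b_2,\mu_2$. We apply Lemma 3.2 to $(u,w_1,\sigma_2)$.

In the following definitions, everything is evaluated at $t=t_0$, $\theta_1=\theta_1^\circ$ and $y=Y$. Put
$$m_2=\mu_2,\qquad v_2=\partial_t\mu_2,\qquad H=\pm\,\partial_\theta\Theta_1\cdot b_2(0,Y),$$
with the sign chosen so that $H\,\partial_t^2\Theta_1<0$. Define
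$$\omega=\Big(\frac{-Hv_2^2}{4\,\partial_t^2\Theta_1}\Big)^{2/3},\qquad \theta_2^*=m_2+\omega,$$
$$\theta_1^*=\theta_1^\circ-\frac{Hv_2}{2\sqrt\omega\,\partial_t\partial_\theta\Theta_1},\qquad \theta_0^*=\theta_0^\circ+\partial_\theta\Theta_1\cdot(\theta_1^*-\theta_1^\circ).\tag{4}$$
Since $|H|\asymp R^3P^{-2}$, we have $\omega\asymp R^2$. The *shift* $\theta^*-(\theta_0^\circ,\theta_1^\circ,m_2)$ is $O(R^2)$.

**Lemma 3.3.** *Let $|\theta_j-\theta_j^*|\le2\Delta$ for $j=1,2$. There is a smooth function $\Theta(t)$, $|t-t_0|\le\delta$, such that*
$$\Psi=(G+\theta_2)\circ f^{|w_2|}\circ(G+\theta_1)\circ f^{|w_1|}\circ(G+\Theta(t))$$
*makes $u$ quadratically tangent to $s$, and*
$$\Theta(t_0)=\theta_0^*+O(\Delta),\qquad |\Theta'|\lesssim P\delta,\qquad |\Theta''|\lesssim P .$$

*Proof.* Write $t=t_0+R^2\hat t$ with $|\hat t|\le c$, and put $\omega'=\theta_2-m_2$. As a function of $(y,\hat t)$, with all derivatives,
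$$\theta_2-\mu_2=\omega'-v_2(t-t_0)+\tilde O(R^3P^{-2}).$$
So the pull-back of $s$ is $\sigma_2+R^4P^{-2}k(y,\hat t)$, where $k=R^{-4}P^2z\,b_2$ has all derivatives $\tilde O(1)$. We use the branch of $z$ corresponding to the sign in $H$.

Apply Lemma 3.2 to the admissible curves $\sigma_2+\lambda_2k(y,\lambda_1)$. Its function $\Theta_1$, evaluated at $\lambda=(\hat t,R^4P^{-2})$, is the required $\Theta$. Expand it to first order in $\lambda_2$, using (a) and (d). Then replace $\partial_\theta\Theta_1$, $Y$ and $b_2$ by their values in the definition of $H$. Each relative error is $O(RP^{-20})$, and $R^{1/2}\ll P^{22}$. Hence
$$\Theta(t)=\Theta_1(t,\theta_1)-H\sqrt{\omega'-v_2(t-t_0)}+O(R^{9/2})$$
in the $C^2$ norm with respect to $\hat t$. Differentiating in $t$,
$$\Theta'=\partial_t\Theta_1+\frac{Hv_2}{2\sqrt{\omega'-v_2(t-t_0)}}+O(R^{5/2}),$$
$$\Theta''=\partial_t^2\Theta_1+\frac{Hv_2^2}{4(\omega'-v_2(t-t_0))^{3/2}}+O(R^{1/2}).$$

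By (4) and Lemma 3.2(a), at $(t_0,\theta_1^*,\theta_2^*)$ the main terms cancel up to the displayed errors. Moving $t$ by $\delta$ and $\theta_1,\theta_2$ by $2\Delta$ changes $\Theta''$ by $O(P^{-2}\delta/R^2)=O(P)$. Moving $\theta_1,\theta_2$ changes $\Theta'(t_0)$ by $O(P^{-2}\Delta)=O(P\delta)$. Integrating $\Theta''$ gives the bound on $\Theta'$. The estimate on $\Theta(t_0)$ follows from (4), since $|H|\sqrt\omega\ll\Delta$. ∎

## 4. Abundance of slow tangencies

In this section we estimate the probability that three random translations produce the situation of Lemma 3.3.

Let $J_0,J_1,J_2$ be intervals of length $\asymp\ell^2$, each full for $(t_0,\theta)$ whenever $|\theta|\le\varepsilon$. In the area-preserving case, assume that the values of $\log\Gamma$ on pairs lying in $J_0$ differ by at least $c$ from those on pairs lying in $J_1$.

We call $(\theta_0,\theta_1,\theta_2)\in[-\varepsilon,\varepsilon]^3$ *successful* if Lemma 3.3 applies for some $u,w_1,w_2,s$, and:

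- $|\Theta(t_0)-\theta_0|\le P\delta^2$;
- for $j=0,1,2$, the $j$-th passage takes place within $\tilde O(P^{1/3})$ of the tangency of a pair lying in $J_j$.

**Proposition 4.1.** *For small $P$, the successful triples contain a measurable set of relative measure $\ge\ell^{1/4}$ in $[-\varepsilon,\varepsilon]^3$.*

We shall show that many choices of $(u,w_2,s)$ give well separated points $\theta^*$. One obstacle is that the shift depends on the multiplier of $w_2$ and is much larger than $\Delta$. It could therefore make these points cluster. We deal with this first.

### 4.1. Equalizing multipliers

**Lemma 4.2.** *Let $\pi$ be a word with $p(\pi)\asymp R^2P^{-\eta}$, and $w^-$ a word with $p(w^-)\gtrsim R^{1/2}$. Let $\mathcal V$ be a set of words with $p\asymp P^6$. There are $\mathcal V'\subset\mathcal V$ with $\#\mathcal V'\ge P^{\gamma/8}\#\mathcal V$, and words $w(\mathrm v)=\pi\mathrm v\cdots w^-$ for $\mathrm v\in\mathcal V'$, such that $p(w(\mathrm v))\asymp R^3P^{-2}$ and, on $Q$ at $t=t_0$,*
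$$\big|\partial_xA_{w(\mathrm v)}/\partial_xA_{w(\mathrm v')}\big|=1+O(P^8).$$

*Proof.* Write $\pi=\pi'\beta'\beta$ with $p(\beta')\asymp p(\beta)\asymp P^{10}$. For a fixed tail $w'$, consider the words
$$w=\pi'\beta'\,(\beta\mathrm v\beta')(\beta\mathrm v_1\beta')\cdots(\beta\mathrm v_i\beta')\,\beta w',\qquad \mathrm v,\mathrm v_1,\dots,\mathrm v_i\in\mathcal V,\quad i<n_0 .$$

In Lemma 2.1(d), the point and the slope at a given place are determined by a horizontal curve over the preceding letters and a vertical curve over the following ones. Each block in parentheses is preceded by $\beta'$ and followed by $\beta$. By Lemma 2.1(c), its contribution to $\log|\partial_xA_w|$ depends only on the block, up to $\tilde O(P^{10})$. The contributions of $\pi'\beta'$ and $\beta w'$ do not depend on the blocks, to the same accuracy. Thus
$$\log|\partial_xA_w(x,y)|=\psi_0(x,y)+\psi(\mathrm v)+\psi(\mathrm v_1)+\dots+\psi(\mathrm v_i)+O(P^9),$$
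where we have rounded $\psi$ to take values in $P^9\mathbb Z$. It satisfies $\psi=O(\log1/P)$.

Let $Z_i$ be the set of sums of $i$ values of $\psi$, with $Z_0=\{0\}$. Then $\#Z_{n_0}\le P^{-10}$. Since $n_0\gamma/8\ge10$, some $i<n_0$ satisfies $\#Z_{i+1}\le P^{-\gamma/8}\#Z_i$.

The map $(\mathrm v,z)\mapsto\psi(\mathrm v)+z$ from $\mathcal V\times Z_i$ to $Z_{i+1}$ then has a fiber with at least $P^{\gamma/8}\#\mathcal V$ elements. Their first components are distinct. They form $\mathcal V'$, and the second components determine $\mathrm v_1,\dots,\mathrm v_i$.

With $w'=w^-$ we have
$$p(w)\gtrsim R^2P^{27(n_0+1)}R^{1/2}\gg R^3P^{-2}.$$
Inserting a suitable number of copies of one letter before $w^-$, the same number for all $\mathrm v$, gives $p(w)\asymp R^3P^{-2}$. ∎

### 4.2. Proof of Proposition 4.1

Put $L_0=L_1=P^{1/3}$ and $L_2=R^{1/2}$. Fix $\xi\in[-\varepsilon/2,\varepsilon/2]^3$. We show that the successful triples with $\theta_j=\xi_j+O(L_j)$ have measure
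$$\gtrsim P^{\gamma/8+11\Lambda\eta}L_0L_1L_2 .\tag{5}$$
Since $\gamma/8+11\Lambda\eta<\gamma/4$, the proposition follows by letting $\xi$ run over a grid with spacings $CL_j$.

*Step 1. Choice of the words.* By Lemma 2.2 there are pairs $(u_j,s_j)$ lying in $J_j$ with $m[u_j,s_j]=\xi_j$. Let $w_j^-$ be a final segment of the itinerary of $u_j$ with $q(w_j^-)\asymp L_j$. Let $w_j^+$ be an initial segment of that of $s_j$ with $p(w_j^+)\asymp L_j$.

Since $p(w_0^+)p(w_1^-)\gtrsim P^{2/3}$, we can fix a word $w_1=w_0^+\cdots w_1^-$ with $p(w_1)\asymp P$. Put $\Delta_1=\Delta P^{-\eta}$ and $\rho_1=R^2P^{-\eta}$. By Lemma 2.3, choose:

- $\gtrsim(L_0/\Delta_1)^{1-\eta}$ unstable leaves $u$ over $w_0^-$, mutually $\gtrsim\Delta_1$ apart;
- $\gtrsim(L_2/\Delta_1)^{1-\eta}$ stable leaves $s$ over $w_2^+$, mutually $\gtrsim\Delta_1$ apart;
- $\gtrsim(L_1/\rho_1)^{1-\eta}$ extensions $\pi$ of $w_1^+$, separated at scale $\rho_1$;
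- for each $\pi$, $\gtrsim(\rho_1/\Delta_1)^{1-\eta}$ extensions $\pi\mathrm v$, separated at scale $\Delta_1$.

Since $\Delta_1/\rho_1=P^6$, Lemma 4.2 applies to each $\pi$, with $w^-=w_2^-$. It yields the words $w_2$. The number of triples $(u,w_2,s)$ so obtained is
$$\gtrsim P^{\gamma/8}L_0L_1L_2\,\Delta_1^{-3+3\eta}.\tag{6}$$
For each triple, the curves involved at the $j$-th passage are $\tilde O(L_j)$-close to $u_j$ and $s_j$. Thus Section 3 applies, (2) holds in the area-preserving case, and $\theta_j^*=\xi_j+O(L_j)$.

*Step 2. Separation.* We claim that the points $\theta^*$ of two distinct triples are $\gtrsim\Delta_1$ apart.

First suppose that the triples have the same $\pi$, and that $|\hat u-\hat u'|\lesssim\rho_1$. By Lemmas 2.1(c) and 3.2, the quantities entering (4) agree up to a relative error $O(R^{1/3})$, with one exception. The exception is the factor $|\partial_xA_{w_2}|$ in $H$, which agrees up to $O(P^8)$ by Lemma 4.2. So in this case
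$$\text{the two shifts differ by }O(R^2P^8)\ll\Delta .\tag{7}$$

In general, let $\rho$ be the larger of $|\hat u-\hat u'|$ and the distance between $\sigma_2$ and $\sigma_2'$ at height $y_*$. We count the latter as $0$ if $w_2=w_2'$, in which case it is $\tilde O(R^3P^{-2})$.

Suppose $\rho>0$, so that $\rho\gtrsim\Delta_1$. By Lemma 2.1(c), the curves
$$u+\lambda(u'-u)/\rho,\qquad \sigma_2+\lambda(\sigma_2'-\sigma_2)/\rho,\qquad 0\le\lambda\le\rho,$$
are admissible. For one of them, the $\lambda$-derivative has constant sign and size $\asymp1$. Integrating Lemma 3.2(c), we see that the two points $(\theta_0^\circ,\theta_1^\circ)$ are $\asymp\rho$ apart. If $\rho\ge c\rho_1$, the shifts are negligible, being $O(R^2)$. Otherwise the two words $\pi$ coincide, and (7) applies.

If $\rho=0$, then $s\ne s'$. The values of $m_2$ differ by $\gtrsim\Delta_1$, and (7) applies again. This proves the claim.

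*Step 3. The contribution of one triple.* Fix $(u,w_2,s)$, and fix $\theta_1,\theta_2$ within $\Delta$ of $\theta_1^*,\theta_2^*$. Put $\rho_0=P\delta^2=R^4P^7$. By Lemma 2.3 there are $\gtrsim(\Delta/\rho_0)^{1-\eta}$ unstable leaves $u'$ within $\Delta$ of $u$, mutually $\gtrsim\rho_0$ apart.

By Lemma 3.2(c) and (7), replacing $u$ by $u'$ changes $\theta_0^*$ by $O(\Delta)$, and changes $\theta_1^*,\theta_2^*$ by $o(\Delta)$. So Lemma 3.3 applies to each $u'$, and its value $\Theta(t_0)$ is $\theta_0^*+O(\Delta)$. Interpolating between two such leaves and using Lemma 3.2(d), we see that these values are mutually $\gtrsim\rho_0$ apart.

Any $\theta_0$ within $\rho_0$ of one of these values gives a successful triple. Integrating over $\theta_1,\theta_2$, we obtain a set of successful triples of measure $\gtrsim\Delta^3\rho_0^\eta$, within $O(\Delta)$ of $\theta^*$.

By Step 2, these sets are disjoint for different $(u,w_2,s)$. Multiplying by (6) gives (5), because
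$$(\Delta/\Delta_1)^3\,\Delta_1^{3\eta}\rho_0^{\eta}\ge P^{(10\Lambda+28)\eta}\ge P^{11\Lambda\eta}.\qquad∎$$

## 5. Construction of the perturbation

In this section we prove Proposition 2.4. An *$h$-grid* is a set of equally spaced points of $I$, including its endpoints, with spacing between $h/2$ and $h$. To each grid point we attach a smooth cut-off function. It equals $1$ within $0.6$ spacings of the point and vanishes beyond $0.9$ spacings, and its $i$-th derivative is $O(h^{-i})$.

### 5.1. Cells

Let $J$ be full for $(t,0)$, of length bounded below. By Lemma 2.2, its middle third contains at least $\ell^{-2/3}$ good intervals of length $\asymp\ell^2$, mutually $\ge\ell^{0.9}$ apart. The middle half of each remains full for $(t',\theta)$ whenever $|t'-t|,|\theta|\le\ell^3$.

By Lemma 2.1(c), the tangencies of the pairs lying in one such interval occur within $\tilde O(\ell^2)$ of one point of $G(D)$. The disc of radius $\ell$ around this point is called a *cell*. The cells coming from $J$ are mutually $\gg\ell$ apart.

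In each cell, take a compactly supported Hamiltonian vector field which equals $\partial_x$ on the concentric disc of radius $\ell/2$. We obtain all of them by rescaling one fixed field. To *translate by $\theta(t)$ in the cell* means to compose $f_t$ on the left with the time-$\theta(t)$ map of this field.

By (H1), this leaves the horseshoe unchanged, and replaces $G$ by $G+\theta(t)$ near the center of the cell. If $\|\theta\|_{C^2}\le\ell$, rescaling shows that the perturbation has size
$$O\big(\ell^{-r}\|\theta\|_{C^2}\big)\quad\text{in }C^{2,r}.\tag{8}$$

Let $(t^j)$ be an $\ell^3$-grid, with cut-offs $\chi_j$, and let $N_\ell=\lfloor\ell^{-1/2}\rfloor$. Since $N_\ell\ll\ell^{-2/3}$, we can choose successively, for each $j$, up to $6N_\ell$ disjoint cells for the parameter $t^j$ which are disjoint from those chosen for $t^{j-1}$. Translations in these cells, multiplied by $\chi_j$, never interfere with each other.

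### 5.2. A preliminary step in the area-preserving case

**Lemma 5.1.** *In the area-preserving case, an arbitrarily small smooth perturbation achieves the following, for some $c>0$. For each $t\in I$ there are full intervals $J^0,J^1$ for $(t,0)$, of length $\ge c$, such that $\log\Gamma$ on pairs lying in $J^0$ differs by at least $c$ from $\log\Gamma$ on pairs lying in $J^1$.*

*Proof.* Take $2N_\ell$ cells for each $t^j$. In each cell $U$, translate by $\varepsilon_U(t-t^j)\chi_j(t)$. The $\varepsilon_U\in\{0,\varepsilon\}$ are chosen independently, each value with probability $1/2$. By (8), the perturbation tends to $0$ with $P$.

Let $t$ belong to an $\varepsilon\ell^3$-grid, and let $t^j$ be nearest to it. In the interval of each cell of $t^j$, choose an interval of length $\asymp\varepsilon\ell^2$ which is good for $(t,0)$. Its middle half stays full for all parameters within $\varepsilon\ell^3$ of $t$, and for both values of $\varepsilon_U$.

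On the pairs lying there, the unperturbed $\log\Gamma$ is constant up to $\tilde O(\varepsilon\ell^2)$, by Lemma 2.1(c). The translation replaces $v$ by $v-\varepsilon_U$, and does not change $\kappa$ or $Y_x$. So the two choices of $\varepsilon_U$ give values of $\log\Gamma$ which are $\asymp\varepsilon$ apart.

Hence, for each of $N_\ell$ disjoint pairs of cells, the two values of $\log\Gamma$ differ by $\gtrsim\varepsilon$ with probability at least $1/2$. The probability that all pairs fail is at most $2^{-N_\ell}$. The number of grid points is polynomial in $1/\ell$, so some choice works at all of them. ∎

We fix such a perturbation and call it $F$ again. It satisfies (H1), and the bounds on the increments of $m$ stated after (H2). From now on $P$ tends to $0$ anew. In the dissipative case no preliminary step is needed, and we take $J^0=J^1$ from (H3).

### 5.3. Closing a tangency

**Lemma 5.2.** *In the situation of Lemma 3.3, let $W$ consist of the first $n$ letters of $s$ followed by the last $n$ letters of $u$. There are smooth functions $\Theta_n\to\Theta$ in $C^2$ with the following property. For large $n$ and $|t-t_0|\le\delta$, the translations $(\Theta_n(t),\theta_1,\theta_2)$ produce a periodic orbit with itinerary $w_1,w_2,W$, whose three passages converge to those of the tangency. It is a sink in the dissipative case, and an island in the area-preserving case.*

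*Proof.* Here $P$ is fixed. Let $\Psi$ be as in Lemma 3.3, with a free first translation $\theta$. Put
$$\mathcal D(x,\theta,t)=(\Psi^1-s\circ\Psi^2)(x,u(x)).$$
At the tangency, $\mathcal D=\partial_x\mathcal D=0$ and $\partial_x^2\mathcal D\ne0$. Also $\partial_\theta\mathcal D\ne0$, because the pull-back of $s$ to the end of the first passage is a graph over $y$.

Write $A=A_W$, $B=B_W$ and $z=(x,B(x,y))$. The point $z$ is fixed by $f^{2n}\circ\Psi$, with trace $T_0$, exactly when
$$\Psi^2(z)=y,\qquad \Psi^1(z)=A(x,y),\qquad \operatorname{tr}\left[\begin{pmatrix}1&-A_y\\ B_x&A_xB_y-A_yB_x\end{pmatrix}D\Psi(z)\right]=T_0A_x .$$
Indeed, the displayed matrix is $A_x\,Df^{2n}$.

As $n\to\infty$, $A\to s$ and $B\to u$ with all derivatives. So this system in $(x,y,\theta)$ converges to
$$\Psi^2=y,\qquad \mathcal D=0,\qquad \partial_x\mathcal D=0,$$
which is nondegenerate. The implicit function theorem gives $\Theta_n$, uniformly in $t$.

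In the dissipative case take $T_0=0$. The determinant of the return map tends to $0$, so the orbit is a sink.

In the area-preserving case take $T_0=1$. In the coordinates $(x,y)$ just used, the return map $(x,y)\mapsto(x',y')$ is given by
$$y'=\Psi^2(z),\qquad A(x',y')=\Psi^1(z).$$
Let $(x_0,y_0)$ be the fixed point, and let $p=A_x(x_0,y_0)$. Substitute $(x,y)=(x_0+p\xi,\,y_0+p\zeta)$. Subtract $A(x_0,y')$ from both sides of the second equation and divide by $p^2$. By Lemma 2.1(b), with $C^4$ convergence on bounded sets,
$$\xi'=c_1\xi+c_2\zeta+\tfrac12\partial_x^2\mathcal D\cdot\xi^2+o(1),\qquad \zeta'=c_3\xi+o(1).$$
The trace and the determinant force $c_1\to1$ and $c_2c_3\to-1$.

Thus the limit is linearly conjugate to $(\xi,\zeta)\mapsto(\xi+\xi^2-\zeta,\ \xi)$. The origin is an island of this map (Appendix A.2), and this property is open. ∎

### 5.4. Proof of Proposition 2.4

For each $t^j$ choose $2N_\ell$ triples of cells. In each triple, the first cell comes from $J^0$ and the other two come from $J^1$. Call half of the triples *even* and the other half *odd*.

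In each of these cells, translate by $\theta_U\chi_j(t)$, where the $\theta_U$ are independent and uniformly distributed in $[-\varepsilon,\varepsilon]$. By (8), this perturbation has size $O(\varepsilon\ell^{-r-6})=O(\ell)$.

Let $(t_i)$ be a $\delta$-grid, with cut-offs $\tilde\chi_i$. Fix $i$, and let $t^j$ be nearest to $t_i$. Then $\chi_j=1$ within $\delta$ of $t_i$, and Proposition 4.1 applies with $t_0=t_i$ to every triple of $t^j$. The probability that no triple with the parity of $i$ is successful is at most
$$(1-\ell^{1/4})^{N_\ell}\le\exp\big(-\tfrac12\ell^{-1/4}\big).$$
There are $O(1/\delta)$ grid points, a number polynomial in $1/\ell$. So we can fix the $\theta_U$ in such a way that every $t_i$ has a successful triple of its own parity.

For this triple, with translations $(\theta_0,\theta_1,\theta_2)$, Lemma 3.3 gives
$$|\Theta-\theta_0|\lesssim P\delta^2,\qquad |\Theta'|\lesssim P\delta,\qquad |\Theta''|\lesssim P\qquad\text{for }|t-t_i|\le\delta .$$
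The functions $\Theta_n$ of Lemma 5.2 satisfy the same bounds for large $n$. In the first cell of the triple, add the translation
$$(\Theta_n(t)-\theta_0)\,\tilde\chi_i(t).$$
Its $C^2$ norm is $O(P)$. By (8), the additional perturbation has size $O(P\ell^{-r})$, which tends to $0$.

Every $t\in I$ satisfies $\tilde\chi_i(t)=1$ for some $i$. The only other cut-offs which may be nonzero at $t$ are $\tilde\chi_{i\pm1}$, and the corresponding triples use other cells. So the translations in the triple of $t_i$ are exactly $(\Theta_n(t),\theta_1,\theta_2)$.

The three passages end within $\tilde O(\ell^2)$ of the centers of their cells. By (H1), no other point of the orbit is affected by the perturbation. Lemma 5.2 therefore gives a sink or an island. It visits the first cell once per period, so its period is at least $2n$. ∎

## 6. Proofs of the theorems

### 6.1. The residual sets

Let $I$ range over the intervals $T\cap[t',t'']$ with rational $t',t''$. Let $U'$ range over the finite unions of members of a countable basis of $\Sigma$. Let $\mathcal G(I,U',n)$ be the set of families which have, for every $t\in I$, a sink of period $>n$ in $U'$. In $\mathcal F^r_\omega$ we use islands instead of sinks.

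These sets are open, because $I$ is compact and such orbits persist. Let $\mathcal R$, respectively $\mathcal R_\omega$, be the complement of the union of their boundaries. It is residual, and any of its elements which lies in the closure of some $\mathcal G(I,U',n)$ lies in that set.

It therefore suffices to verify the hypotheses of Proposition 2.4 for all smooth families near a given one, on an interval around each parameter in question.

### 6.2. Proof of Theorem A

Let $(u_*,s_*)$ be the tangent leaves, and let $z_*$ be the tangency point on $u_*$. The point $G(z_*)$ is not periodic, since its forward iterates lie in $\bigcup_af(V_a)$.

Choose $D$, $\mathcal L^u$ and $\mathcal L^s$ as small neighborhoods of $z_*$, $u_*$ and $s_*$. Then (H1) and (H2) hold for $t$ near $t^*$. They also hold for all nearby families, since the distortion constant in Lemma 2.1(c) depends only on $C^2$ bounds. The thickness remains $>\tau_r$.

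If $D$ is small, the orbits described in Proposition 2.4 stay in some $U'\subset U$. Indeed, each of their points either follows the orbit of tangency or has a long past and a long future in the strips.

Since the tangency is a first one, $v<0$, and $m[u,s]\ge0$ at $t^*$ for all pairs. Hence $\hat s_*$ is the left endpoint of $K_t^s$ and $\bar u_*$ is the right endpoint of $K^u_{t,0}$. Moreover $s_*$ and $u_*$ each border a gap of the whole lamination.

For $t>t^*$ close to $t^*$, the interval $J=[\hat s_*,\bar u_*]$ has length $\asymp t-t^*$. By (1), applied to those bordering gaps, $J$ meets no gap of either set longer than $2|J|/\tau_r$. Its middle half is therefore full for all nearby parameters and all nearby families. This is (H3) on an interval around $t$, and Sect. 6.1 completes the proof. ∎

### 6.3. Proof of Theorem B

We use a horseshoe of the kind constructed by Duarte [Du]. Fix a small $\epsilon_0>0$, and let $k$ be large. Below, $o(1)$ refers to $k\to\infty$. Put
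$$\phi(x)=2x+k\sin2\pi x,\qquad J=[-\tfrac12+\epsilon_0,\tfrac12-\epsilon_0],\qquad Q=J\times J .$$
For each integer $n$ and each monotone branch of $\phi$, let
$$A(x,y)=B(x,y)=\phi^{-1}(x+y+n).$$
Keep those branches whose range lies in $\operatorname{int}J$, at distance more than $\epsilon_0$ from $\pm\frac14$. They define a horseshoe, which persists for nearby $k$. On their ranges $|\phi'|\ge c\epsilon_0k$ and $|\phi''|\le Ck$. So all words have distortion $1+o(1)$, and the leaves have slope, curvature and $k$-derivative $o(1)$.

At the first level, the stable Cantor set has two large gaps of length $2\epsilon_0+o(1)$ around $\pm\frac14$. The rest of $J$ is tiled, up to $o(1)$, by pieces of length $o(1)$, separated by small gaps of relative length $O(\epsilon_0)$. Each piece repeats this picture almost affinely.

A small gap is flanked by two pieces which are $\ge c/\epsilon_0$ times longer. A large gap lies at distance at least $1/5$ of its parent piece from the ends of that piece, and from the other large gap. Hence (1) holds with $\tau=c/\epsilon_0$. The same is true of the unstable Cantor set by symmetry. We choose $\epsilon_0$ so that the thickness exceeds $\tau_r$.

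Take $N=1$ and $D=[\frac14-\frac1k,\frac14+\frac1k]\times J'$. Here $J'$ is an interval of length $1/10$ such that $J'$ and $\phi(\frac14)-J'$ (mod $1$) both lie well inside $J$. Let $\mathcal L^s$ consist of all stable leaves, and let $\mathcal L^u$ consist of the unstable leaves crossing the middle of $D$.

The points of $G(D)$ have ordinate close to $\frac14$, so they avoid the images of the strips. We have
$$E[u,s](x)=s(x)+u(x)-\phi(x)+\text{const},\qquad E''\sim4\pi^2k,\qquad v=-1+o(1),\qquad E_y=1 .$$
The derivative $E'$ changes sign in $D$. This gives (H1) and (H2).

The set $K^u_{k,0}$ is an almost isometric copy of a part of the unstable Cantor set, of diameter bounded below, and it lies in the convex hull of $K^s_k$. All bounded gaps of the two sets have length $O(\epsilon_0)$. This gives (H3), with room to spare.

These conditions hold on an interval around $k$, for all families near the standard one. Cover $T$ by finitely many such intervals, and let $\mathcal U$ be the intersection of the corresponding neighborhoods. Sect. 6.1 completes the proof. ∎

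## Appendix

### A.1. Proof of Lemma 2.1

The orbit segment with itinerary $w$ and prescribed $x_n,y_0$ is the fixed point of the system
$$x_i=A_{w_i}(x_{i+1},y_i),\qquad y_{i+1}=B_{w_i}(x_{i+1},y_i),\qquad 0\le i<n .$$
This is a uniform contraction in the supremum norm, with derivatives bounded independently of $n$. Hence every $x_i,y_i$ has derivatives in $(x_n,y_0,t)$ bounded independently of $w$. The influence of $x_n$ on the $i$-th point decays exponentially in $n-i$, and that of $y_0$ decays exponentially in $i$.

Let $\sigma_i$ be the slope of the $i$-th image of the initial horizontal line. It equals $\partial_xB$ for the prefix of length $i$, so $|\sigma_i|<1$ and its derivatives are bounded. Along this curve,
$$\frac{dx_i}{dx_{i+1}}=\frac{\partial_xA_{w_i}}{1-\sigma_i\,\partial_yA_{w_i}} .$$
Taking logarithms and summing gives (d), and the $O(n)$ bounds in (b).

The first derivatives of $\varphi_i$ in $x_n,y_0$ decay exponentially with the distance of $i$ from the ends of the word. This gives the classical $O(1)$ distortion bound, and with it $p(ww')\asymp p(w)p(w')$. The assertions about $B_w$ and $q$ follow from $\partial_yB_w=\partial_xA_w\det Df^n$.

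For (c), write the difference of the two curves as
$$(\xi'-\xi)\int_0^1\partial_xA_w(\xi+h(\xi'-\xi),y)\,dh$$
and use (b). If the next letters differ, then $|\xi'-\xi|\ge c$, because the strips are disjoint. ∎

### A.2. The twist coefficient

The map $(\xi,\zeta)\mapsto(\xi+\xi^2-\zeta,\xi)$ is the recurrence $\xi_{n+1}+\xi_{n-1}=\xi_n+\xi_n^2$. Its eigenvalues at the origin are $e^{\pm i\pi/3}$, which have no resonance of order $\le4$.

To compute the normal form, substitute
$$\xi_n=h\cos n\psi+h^2(a_0+a_2\cos2n\psi)+O(h^3).$$
The terms of order $h^2$ give $a_0=\frac12$ and $a_2=-\frac14$. The resonant term of order $h^3$ gives
$$2\cos\psi-1=(2a_0+a_2)h^2=\tfrac34h^2$$
to leading order. So the first Birkhoff coefficient is nonzero. ∎
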